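\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\E{{\mathbb E}}
\def\Qb{\overline{\Q}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\cV{{\mathcal V}}
\def\sM{{\mathsf M}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{The sharp Elekes--Szab\'o exponent\\ when one of the three sets is structured}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F\in\C[x,y,z]$ be an irreducible polynomial of constant degree that involves all three variables and does not have the group-related form of Elekes and Szab\'o, and let $A,B,C\subset\C$ have size $n$. We prove that $F$ has at most $n^{3/2}(K\log n)^{O(1)}$ zeros in $A\times B\times C$ if $|C+C|\le K|C|$, or if the elements of $C$ are algebraic numbers of degree and logarithmic height at most $K$. The sets $A,B$ and the coefficients of $F$ are arbitrary. The exponent $3/2$ is best possible; the known general exponents are $11/6$ over $\C$ and $12/7$ over $\R$.

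The proof uses a large sieve in place of an incidence bound. One of its inputs is the zero-free half-plane for Dedekind zeta functions obtained in recent preprints.
\end{abstract}

\section{Introduction}\label{sec:intro}
In 2012, building on work of Elekes and R\'onyai \cite{ER}, Elekes and Szab\'o \cite{ES} determined which surfaces can contain nearly $n^2$ points of an $n\times n\times n$ grid. Let $F\in\C[x,y,z]$ be irreducible of degree $d$ and involve all three variables, and write $Z(F)$ for its zero set. Such an $F$ is \emph{special} if, near each of its points outside some curve, $Z(F)$ is given by an equation
\[
\varphi_1(x)+\varphi_2(y)+\varphi_3(z)=0
\]
with invertible analytic functions $\varphi_i$. Otherwise it is \emph{non-special}. Their theorem says that if $F$ is non-special and $A,B,C\subset\C$ have size $n$, then
\[
M:=|Z(F)\cap(A\times B\times C)|
\]
is $O_d(n^{2-\eta})$ for some $\eta=\eta(d)>0$.

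The main quantitative question is to find the true exponent. Raz, Sharir, and de Zeeuw \cite{RSZ} proved $M=O_d(n^{11/6})$, and Solymosi and Zahl \cite{SZ} obtained $O_d(n^{12/7})$ over $\R$. In the other direction, Makhul, Roche-Newton, Warren, and de Zeeuw \cite{MRWZ} observed that the non-special polynomial
\begin{equation}\label{eq:example}
F=(x-y)^2+x-z\qquad\text{has}\quad M=\Omega(n^{3/2})\quad\text{for}\quad A=B=C=\{1,\dots,n\}.
\end{equation}
Better upper bounds are known in restricted settings. Makhul, Roche-Newton, Stevens, and Warren \cite{MRSW} treated a family of polynomials on three sets of rationals, assuming the Uniformity Conjecture for rational points on curves. Harrison, Mudgal, and Schmidt \cite{HMS}, improving on Bays and Breuillard \cite{BB}, found the optimal saving when all the variables range over a set of small doubling in a one-dimensional algebraic group other than $(\C,+)$.

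\paragraph{Our results.}
We show that $3/2$ is the true exponent as soon as \emph{one} of the three sets has additive or arithmetic structure. In the next three theorems, $F\in\C[x,y,z]$ is any non-special polynomial of degree $d$, the sets $A,B,C\subset\C$ have size at most $n$, where $n\ge3$, and $c$ depends only on $d$.

\begin{theorem}[{\bf Small doubling}]\label{thm:doubling}
If $|C+C|\le K|C|$ with $K\ge2$, then
\[
|Z(F)\cap(A\times B\times C)|\le n^{3/2}(K\log n)^{c}.
\]
\end{theorem}

Write $h$ for the absolute logarithmic Weil height. Call an algebraic number \emph{$L$-short} if its degree and its height are both at most $L$. For example, a fraction $a/b$ with $|a|,|b|\le e^L$ is $L$-short.

\begin{theorem}[{\bf Small height}]\label{thm:height}
If every element of $C$ is $L$-short, with $L\ge2$, then
\[
|Z(F)\cap(A\times B\times C)|\le n^{3/2}(L\log n)^{c}.
\]
\end{theorem}

By \eqref{eq:example}, the exponent $3/2$ cannot be lowered in either theorem. No number field is fixed in Theorem \ref{thm:height}, and this is relevant to recent developments. Numbers of degree about $\log n$, taken from class field towers, have been used to disprove the sum-product conjecture over $\R$ \cite{BSSZ} and Elekes's conjecture on expanding polynomials \cite{Poh}. Theorem \ref{thm:height} shows that no construction of this kind can raise the exponent in \eqref{eq:example}.

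Both theorems come from the following one. Theorem \ref{thm:height} is its case $r=1$, $\omega_1=1$.

\begin{theorem}[{\bf General form}]\label{thm:general}
Let $\omega_1,\dots,\omega_r\in\C$ and $r,D,H\ge1$. Suppose that each $z\in C$ can be written as $s_1\omega_1+\dots+s_r\omega_r$, where the $s_i$ are algebraic numbers of height at most $H$ with $[\Q(s_1,\dots,s_r):\Q]\le D$. Then
\[
|Z(F)\cap(A\times B\times C)|\le n^{3/2}\big((2D)^rH\log n\big)^{c}.
\]
\end{theorem}

Two qualifications are needed. First, we do not settle the problem for three arbitrary sets. Our bounds improve on the general ones only when $K$ or $L$ is below a small power of $n$. Second, all three theorems use the existence of a zero-free half-plane common to all Dedekind zeta functions (Theorem \ref{thm:qrh}). We quote this from preprints of 2026 and have not checked its proof. It is also a weak consequence of the extended Riemann hypothesis, and it enters only through Lemma \ref{lem:primes}.

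\paragraph{Discussion.}
The proofs in \cite{RSZ,SZ} end with a bound of Szemer\'edi--Trotter type. We use the curves constructed in \cite{RSZ} for another purpose. They show that, apart from $O(n^{3/2})$ zeros, the relevant elements of $A$ and $B$ are determined up to boundedly many choices by boundedly many elements of $C$. This lets us move the whole configuration to one made of short algebraic numbers.

We then show that a non-special surface, in suitable coordinates $u,v,w$, is a cover of the $(u,v)$-surface that stays irreducible under all separate algebraic substitutions in $u$ and in $v$. On most zeros $w$ is nevertheless rational over the field generated by $u$, $v$ and the coefficients. So these zeros are exceptions to Hilbert's irreducibility theorem, and we count them by sieving.

The link between the Elekes--Szab\'o problem and rational points on covers appears in \cite{MRSW}. A square-root saving in Hilbert's theorem for integer boxes is due to Cohen \cite{Coh}. Our sieve is modelled on the square sieve of Heath-Brown \cite{HB}, and it controls residue classes through the prime factors of differences, as Gallagher does in \cite{Gal}. It needs an essentially optimal bound for the norm of a matrix over $\F_p$. A weaker bound of this type underlies Tao's algebraic regularity lemma \cite{Tao}, and we strengthen it using the integrality of Deligne's weights.

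\paragraph{Applications.}
Since two of the sets are unrestricted, the theorems apply directly to the geometric problems of \cite{ES,RSZ}. For instance, take three families of $n$ concentric circles with non-collinear centers, one of which has equally spaced radii. Then there are at most $n^{3/2}(\log n)^{O(1)}$ triple points, where \cite{SZ} gives $O(n^{12/7})$. There is a similar bound for collinear triples on a curve.

\paragraph{Organization.}
Section \ref{sec:main} proves Theorem \ref{thm:general} from a geometric statement, proved in Section \ref{sec:geometry}, and a sieve bound, proved in Section \ref{sec:sieve}. Section \ref{sec:doubling} deduces Theorem \ref{thm:doubling}, and Section \ref{sec:apps} contains the applications. The facts that we need about heights and primes are in the appendix.

\section{Proof of Theorem \ref{thm:general}}\label{sec:main}
Implied constants may depend on $d$. A \emph{formula} is a first-order formula in the language of fields. Once a parameter $L\ge2$ is given, $X\lesssim Y$ means $X\le L^{O(1)}Y$, and \emph{short} means $L^{O(1)}$-short.

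We use the standard test for being special (see \cite[Lemma 33]{ES}). Regarding $z$ locally as a function of $x,y$ on $Z(F)$, the polynomial $F$ is special if and only if
\begin{equation}\label{eq:test}
\partial_x\partial_y\log(z_x/z_y)\equiv0.
\end{equation}
Indeed, \eqref{eq:test} says that locally $z_x/z_y=\varphi_1'(x)/\varphi_2'(y)$, that is, that $z$ is a function of $\varphi_1(x)+\varphi_2(y)$. The left side of \eqref{eq:test} is a rational expression in the derivatives of $F$. Hence being non-special of degree $d$ is expressed by a formula in the coefficients.

\subsection{Describing \texorpdfstring{$A$ and $B$ in terms of $C$}{A and B in terms of C}}
For $y_1,y_2\in\C$ put
\[
\gamma_{y_1,y_2}:=\{(z_1,z_2)\mid \exists x\ \ F(x,y_1,z_1)=F(x,y_2,z_2)=0\}.
\]
We quote the following from \cite[Lemma 2.3 and Proposition 2.5]{RSZ}.

\begin{proposition}[Raz, Sharir, de Zeeuw]\label{prop:rsz}
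If $F$ is non-special, there is a nonzero $P\in\C[y_1,y_2]$ of degree $O(1)$ with the following properties. If $P(y_1,y_2)\ne0$, then the Zariski closure of $\gamma_{y_1,y_2}$ is empty or a curve of degree at most $d^2$. Each irreducible curve lies in this closure for at most $d^4$ such pairs $(y_1,y_2)$.
\end{proposition}

For every set $\pi$ of $d^6+1$ points of $C\times C$, define
\[
T_\pi:=\{y_1\in\C\mid \exists y_2\ \ P(y_1,y_2)\ne0\ \text{and}\ \pi\subset\gamma_{y_1,y_2}\}.
\]

\begin{lemma}\label{lem:names}
Each $T_\pi$ has at most $s=O(1)$ elements. All but $O(n^{3/2})$ of the zeros $(x,y,z)\in A\times B\times C$ of $F$ have $y\in\bigcup_\pi T_\pi$.
\end{lemma}
\begin{proof}
If $P(y_1,y_2)\neq0$ and $\pi\subset\gamma_{y_1,y_2}$, then some component of the closure contains $d^4+1$ points of $\pi$. By B\'ezout's theorem these points determine the component, and the component allows at most $d^4$ pairs $(y_1,y_2)$. This proves the first claim.

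The surface $Z(F)$ contains $O(1)$ axis-parallel lines \cite[Lemma 2.1]{RSZ}, and we discard the $O(n)$ zeros on them. Let $E$ be the set of remaining zeros with $y\notin\bigcup T_\pi$. By Cauchy--Schwarz there are at least $|E|^2/n$ pairs $(x,y_1,z_1),(x,y_2,z_2)\in E$. There are $O(n)$ choices of $(y_1,y_2)\in B^2$ with $P(y_1,y_2)=0$, and each gives at most $d^2n$ pairs. Any other choice allows at most $d^6$ points $(z_1,z_2)$, each with at most $d$ values of $x$. Thus $|E|^2/n=O(n^2)$.
\end{proof}

Partition $\bigcup T_\pi$ into \emph{$y$-classes}, putting two numbers in the same class if they belong to exactly the same sets $T_\pi$. A class lies in some $T_\pi$, and each other element of $T_\pi$ is separated from it by one further set. So a class is a Boolean combination of at most $s$ of these sets. It is therefore defined by a formula of bounded length, whose parameters are the coefficients of $F$ and $P$ and $O(1)$ elements of $C$. Exchanging the roles of $x$ and $y$ gives a polynomial $P^*$ and \emph{$x$-classes} with the same properties. We keep only the $x$-classes that meet $A$ and the $y$-classes that meet $B$.

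\subsection{Reduction to short numbers}

\begin{lemma}\label{lem:reduce}
Under the hypotheses of Theorem \ref{thm:general}, put $L:=(2D)^rH\log n$. There are a non-special $F'$ of degree $d$ with short coefficients, and sets $A',B',C'$ of $O(n)$ short numbers, such that
\[
M\le s^2\,|Z(F')\cap(A'\times B'\times C')|+O(n^{3/2}).
\]
\end{lemma}
\begin{proof}
Let $\tau\in\C^m$, with $m=r+O(1)$, list $\omega_1,\dots,\omega_r$ and the coefficients of $F,P,P^*$. Fix a representation $z=\sum s_i\omega_i$ for each $z\in C$, and a defining formula for each class. Any $\tau'\in\C^m$ then gives a polynomial $F'$, a number $z'=\sum s_i\omega_i'$ for each $z\in C$, and a set $\alpha'$ for each class $\alpha$, defined by the same formula with the new parameters. The following $O(n^3)$ statements hold for $\tau'=\tau$.
\begin{enumerate}
\item $F'$ is non-special of degree $d$.
\item Distinct $z\in C$ give distinct $z'$.
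\item Each $\alpha'$ has at most $s$ elements. Distinct $x$-classes give disjoint sets, and so do distinct $y$-classes.
\item If $\alpha$ is an $x$-class, $\beta$ is a $y$-class, $z\in C$, and $F$ has a zero in $\alpha\times\beta\times\{z\}$, then $F'$ has a zero in $\alpha'\times\beta'\times\{z'\}$.
\end{enumerate}
Each statement is a formula of bounded length in $O(1)$ coordinates of $\tau'$ and $O(1)$ of the numbers $z'$. By quantifier elimination, its truth depends only on which of $O(1)$ polynomials vanish at $\tau'$. Each of these polynomials has degree $O(1)$, height $O(rH)$, and coefficients in a number field of degree $D^{O(1)}$.

Lemma \ref{lem:point} now provides a $\tau'$ that satisfies all the statements, generates a field of degree $(2D)^{O(r)}$, and has coordinates of height at most $2^{O(r)}(H+\log n)$. Let $A'$ and $B'$ be the unions of the sets coming from the $x$-classes and the $y$-classes, and let $C':=\{z'\mid z\in C\}$. The coefficients of $F'$ and the elements of $C'$ are short. By Lemma \ref{lem:short}(a), so are the elements of $A'$ and $B'$.

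By Lemma \ref{lem:names}, all but $O(n^{3/2})$ of the original zeros lie in boxes $\alpha\times\beta\times\{z\}$. Each box holds at most $s^2$ zeros, and different occupied boxes give different zeros of $F'$.
\end{proof}

It remains to prove the following statement, which is symmetric in the three variables.

\begin{proposition}\label{prop:short}
Let $L\ge\max\{2,\log n\}$. If $F$ is non-special, and its coefficients and the elements of $A,B,C$ are $L$-short, then $M\lesssim n^{3/2}$.
\end{proposition}

\subsection{A change of coordinates}\label{sec:setup}
The next proposition is proved in Section \ref{sec:geometry}. It concerns only $F$.

\begin{proposition}\label{prop:key}
Let $k\subset\C$ be algebraically closed and let $F\in k[x,y,z]$ be non-special. After permuting the variables, there are irreducible affine curves $U,V$ over $k$, a polynomial $G\in k[U\times V][w]$ of degree $m\ge2$ in $w$, and a nonzero $\Delta\in k[U\times V]$, divisible by the leading coefficient and by the discriminant of $G$, such that
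\[
S:=\{(u,v,w)\in U\times V\times\mathbb A^1\mid G(u,v,w)=0,\ \Delta(u,v)\neq0\}
\]
has the following properties.\\
$(a)$ There are regular functions $\xi$ on $U$ and $\eta$ on $V$ with finite fibers, and a plane curve $\Phi$ containing no axis-parallel line, such that for every $(x,y,z)\in Z(F)$ outside some curve there is $(u,v,w)\in S$ with $\xi(u)=x$, $\eta(v)=y$, and $(z,w)\in\Phi$.\\
$(b)$ For $w\neq w'$, the number of $(u,v)$ with $(u,v,w),(u,v,w')\in S$ is finite, and bounded independently of $w,w'$.\\
$(c)$ For every $I\subset\{1,2\}^2$, the variety
\[
S_I:=\big\{(u_1,u_2,v_1,v_2,(w_{ij})_{(i,j)\in I})\ \big|\ u_i\in U,\ v_j\in V,\ (u_i,v_j,w_{ij})\in S\text{ for }(i,j)\in I\big\}
\]
is irreducible of dimension $4$.
\end{proposition}

We need these objects uniformly in $F$, and also modulo primes. The non-special polynomials of degree $d$ form a constructible set over $\Q$. Let $\cV$ be a locally closed $\Q$-irreducible subvariety of this set. By Noetherian induction, it suffices to prove Proposition \ref{prop:short} on a dense open subset of each such $\cV$, with constants depending on $\cV$. Only finitely many $\cV$ are then used for each $d$.

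Let $k$ be the algebraic closure of $\Q(\cV)$, embedded in $\C$, and apply Proposition \ref{prop:key} to the generic member of $\cV$. Let $R\subset k$ be a finitely generated ring containing the coefficients of this polynomial and of all the objects produced. After inverting finitely many elements of $R$, all the conclusions persist, with uniform bounds, under every homomorphism from $R$ to an algebraically closed field. For irreducibility and dimension this is \cite[9.7.7 and 9.2.6]{EGA}, and for the rest it follows from quantifier elimination.

Fix generators of $R$. They are integral over the coordinate ring of some dense affine open $\cV_0\subset\cV$. So every $F\in\cV_0$ with $L$-short coefficients comes from a homomorphism $R\to\Qb$, which sends the generators to short numbers by Lemma \ref{lem:short}(a). We use the letters $U,V,G,\Delta,S$ also for the specialized objects, and write $\K_0$ for the number field generated by the image of $R$.

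\subsection{Counting the zeros}
We now prove Proposition \ref{prop:short} for $F\in\cV_0$. Put
\[
\tilde A:=\xi^{-1}(A),\qquad \tilde B:=\eta^{-1}(B),\qquad \tilde C:=\{w\mid (z,w)\in\Phi\text{ for some }z\in C\},
\]
and $E:=S\cap(\tilde A\times\tilde B\times\tilde C)$. The three sets have size $O(n)$, and their elements have short coordinates. A curve of bounded degree contains $O(n)$ points of $A\times B\times C$, so property $(a)$ gives $M=O(|E|+n)$.

\begin{lemma}\label{lem:galois}
The number of $(u,v,w)\in E$ with $w\notin\K_0(u,v)$ is $\lesssim n$.
\end{lemma}
\begin{proof}
For $\sigma\in\mathrm{Gal}(\Qb/\K_0)$, let $E_\sigma$ be the set of $(u,v,w)\in E$ such that $\sigma$ fixes $u$ and $v$ and moves $w$. For such a triple, $(u,v,\sigma w)$ is also in $S$. By property $(b)$, each $w\in\tilde C$ occurs in $O(1)$ triples of $E_\sigma$, so $|E_\sigma|=O(n)$. Now choose $\sigma$ according to Haar measure. A triple with $w\notin\K_0(u,v)$ lies in $E_\sigma$ with probability at least $1/(2[\K_0(u,v):\K_0])\ge L^{-O(1)}$. Taking expectations gives the lemma.
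\end{proof}

By Theorem \ref{thm:sieve} below, the other triples of $E$ involve $\lesssim n^{3/2}$ pairs $(u,v)$, and each pair occurs in at most $m$ triples. Hence $M\lesssim n^{3/2}$. This proves Proposition \ref{prop:short} and Theorem \ref{thm:general}.

\section{Proof of Proposition \ref{prop:key}}\label{sec:geometry}
Let $k(x,y,z)$ be the function field of $Z(F)$. Any two of $x,y,z$ are algebraically independent over $k$. Inside an algebraic closure of this field, let $\cX,\cY,\cZ$ be the algebraic closures of $k(x),k(y),k(z)$. The compositum $\cX\cY$ is the union of the fields $k(U\times V)$, where $U$ and $V$ run over the curves covering the $x$-line and the $y$-line.

\subsection{A criterion for the special form}

\begin{lemma}\label{lem:criterion}
If each of the fields $\cX\cap\cY\cZ$, $\cY\cap\cX\cZ$, $\cZ\cap\cX\cY$ is larger than $k$, then $F$ is special.
\end{lemma}
\begin{proof}
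Choose nonconstant elements $a,b,c$ of these three fields, in this order. There are smooth projective curves $U,V,W$ with
\[
x,a\in k(U)\subset\cX,\qquad y,b\in k(V)\subset\cY,\qquad z,c\in k(W)\subset\cZ,
\]
such that $a\in k(V\times W)$, $b\in k(U\times W)$, and $c\in k(U\times V)$. Since $c$ is an algebraic function of $z$,
\[
\rho:=z_x/z_y=c_x/c_y
\]
is a nonzero rational function on $U\times V$. Let $\Gamma\subset U\times V$ be an irreducible curve that is not a fiber of either projection. We claim that $\rho$ is finite and nonzero at a general complex point $p$ of $\Gamma$. At such a point $x,y$ are local coordinates, and $\Gamma$ has a local equation $t$ with $t_x(p)t_y(p)\ne0$.

Suppose first that $c$ is constant on $\Gamma$, possibly $\infty$. Subtracting a constant from $c$, or inverting it, does not change $\rho$. So we may write $c=t^e\varepsilon$ near $p$, with $e\ge1$ and $\varepsilon$ a unit. Then
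\[
\rho=\frac{e\varepsilon t_x+t\varepsilon_x}{e\varepsilon t_y+t\varepsilon_y}
\]
is finite and nonzero at $p$.

Now suppose that $c$ is nonconstant on $\Gamma$. Then $c$ is regular at $p$, and $c(p)$ is not a branch value of $c:W\to\mathbb P^1$. Over a small neighborhood of $p$, the set $\{c(u,v)=c(w)\}\subset U\times V\times W$ is a disjoint union of graphs of analytic maps to $W$. The irreducible surface in $U\times V\times W$ with function field $k(U)k(V)k(W)$ satisfies this equation and maps onto $U\times V$. So it contains one of these graphs, say $w=\lambda(u,v)$.

Write $\beta$ for $b$ regarded as a rational map $U\times W\dashrightarrow\mathbb P^1$. It has finitely many points of indeterminacy, and the $u$-coordinate of $p$ differs from theirs. Hence $b(v)=\beta(u,\lambda(u,v))$ near $p$, with $\beta$ analytic. As $db/dy\neq0$ at $p$, we get $\lambda_y(p)\ne0$, and therefore $c_y(p)\ne0$. The same argument with $a$ gives $c_x(p)\neq0$. This proves the claim.

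Thus the divisor of $\rho$ consists of fibers. For general $v,v_0\in V$, the function $\rho(\cdot,v)/\rho(\cdot,v_0)$ has no zeros or poles on $U$, so it is constant. Therefore $\rho=\rho_1(u)\rho_2(v)$, which gives \eqref{eq:test}.
\end{proof}

\subsection{The surface \texorpdfstring{$S$}{S}}
Put $\Omega:=\cX\cY$. By Lemma \ref{lem:criterion} we may permute the variables so that $\cZ\cap\Omega=k$. Consider those conjugates of $z$ over $\Omega$ that lie in $\cZ$. Some elementary symmetric function $w$ of them is nonconstant. Then $w\in\cZ\setminus\Omega$, so $w$ has degree $m\ge2$ over $\Omega$.

Any two distinct conjugates of $w$ over $\Omega$ are algebraically independent over $k$. To see this, let $\sigma$ be an automorphism over $\Omega$. The fields $\cZ$ and $\sigma\cZ$ are algebraically closed of transcendence degree one, so they coincide or meet in $k$. If they coincide, then $\sigma$ permutes the conjugates of $z$ in $\cZ$ and fixes $w$. Otherwise $\sigma w\notin\cZ$.

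Choose affine curves $U,V$ with $x\in k[U]\subset\cX$ and $y\in k[V]\subset\cY$, such that the minimal polynomial of $w$ over $\Omega$ has coefficients in $k(U\times V)$. Clearing denominators gives $G$. For now let $\Delta$ be the product of its leading coefficient and its discriminant. Then $S$ is \'etale over $U\times V$.

\paragraph{Property $(b)$.}
The variety of $(u,v,w_1,w_2)$ with $(u,v,w_i)\in S$ and $w_1\ne w_2$ is \'etale over $U\times V$. Each of its components is therefore a surface whose generic point consists of two distinct roots of $G$. These are algebraically independent, so the projection to the $(w_1,w_2)$-plane has finite fibers away from a curve. Multiply $\Delta$ by a nonzero function that vanishes on the image of this curve in $U\times V$. Now all fibers are finite, and hence of bounded size.

\paragraph{Property $(a)$.}
Take $\xi=x$ and $\eta=y$, and let $\Phi$ be the irreducible curve relating $z$ and $w$. The irreducible surface with generic point $(x,y,z,u,v,w)$ dominates $Z(F)$. So the image of its open subset $\Delta\ne0$ contains the complement of a curve.

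\paragraph{Property $(c)$.}
Since $S_I$ is \'etale over the irreducible variety $U^2\times V^2$, it suffices to show that its generic fiber is irreducible. Let $u_1,u_2,v_1,v_2$ be independent generic points, and let $w_{ij}$ be a root of $G(u_i,v_j,\cdot)$. It is enough to show that each $w_{ij}$ has degree $m$ over the field generated by the four points and the other three roots. By symmetry we consider $w_{11}$.

Let $k'$ be the algebraic closure of $k(u_2,v_2)$. The field in question lies in the compositum of the algebraic closures of $k'(u_1)$ and $k'(v_1)$. If $G$ were reducible there, it would factor over $k'(U'\times V')$ for some irreducible curves $U',V'$ over $k'$ dominating $U,V$. These curves and the factorization are defined over a finitely generated $k$-subalgebra of $k'$. Specializing at a general $k$-point of this algebra gives such curves and such a factorization over $k$. This contradicts the irreducibility of $G$ over $\Omega$, and completes the proof. \qed

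\section{A sieve bound}\label{sec:sieve}
We keep the ring $R$ and the objects of Section \ref{sec:setup}. Implied constants may depend on them, but not on the homomorphisms applied to $R$.

\begin{theorem}\label{thm:sieve}
Let $L\ge\max\{2,\log n\}$. Let $R\to\Qb$ send the generators to short numbers, and let $\K_0$ be the field generated by its image. Let $\tilde A\subset U(\Qb)$ and $\tilde B\subset V(\Qb)$ be sets of $O(n)$ points with short coordinates. Then the number of $(u,v)\in\tilde A\times\tilde B$ such that $(u,v,w)\in S$ for some $w\in\K_0(u,v)$ is $\lesssim n^{3/2}$.
\end{theorem}

\subsection{A matrix over a finite field}
Given a homomorphism $R\to\F_p$ and a power $q=p^e$, define a matrix indexed by $U(\F_q)\times V(\F_q)$ by
\[
\sM_q(u,v):=|\{w\in\F_q\mid (u,v,w)\in S\}|-1.
\]

\begin{proposition}\label{prop:norm}
The operator norm of $\sM_p$ is $O\big(p^{1/2}(\log p)^{O(1)}\big)$.
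\end{proposition}

Property $(c)$ gives a small power saving for this norm. The next lemma forces the saving up to a full square root.

\begin{lemma}\label{lem:weights}
Let $Y_1,\dots,Y_l\to X$ be morphisms of varieties over $\F_p$. For $a\in X(\F_q)$, let $t_q(a)$ be a fixed integer linear combination of the numbers of $\F_q$-points in the $l$ fibers over $a$. Then
\[
\limsup_{e\to\infty}\Big(\sum_{a\in X(\F_{p^e})}t_{p^e}(a)^2\Big)^{1/e}
\]
is zero or an integer power of $p$.
\end{lemma}
\begin{proof}
By the trace formula, $t_q$ is an integer combination of the trace functions of the higher direct images with compact support of $\Qb_\ell$, where $\ell\ne p$ and we identify $\Qb_\ell$ with $\C$. These sheaves are mixed, with integer weights \cite[3.3.1]{Del}. If $X$ is partitioned into finitely many locally closed pieces, the upper limit is the largest of those for the pieces. So we may assume that $X$ is smooth and connected, of dimension $\delta$, and that $t_q$ is the trace function of $\sum_i n_i[\mathcal F_i]$. Here the $n_i$ are nonzero integers, and the $\mathcal F_i$ are pairwise non-isomorphic irreducible lisse sheaves, pure of integer weights $\nu_i$. If the sum is empty the limit is zero. Otherwise let $\nu:=\max\nu_i$.

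The complex conjugate of the trace function of $\mathcal F_j$ is $q^{\nu_j}$ times that of its dual. Hence
\[
\sum_a t_q(a)^2=\sum_{i,j}n_in_jq^{\nu_j}\sum_{b=0}^{2\delta}(-1)^b\tr\big(\mathrm{Frob}^e\mid H^b_c(X_{\overline\F_p},\mathcal F_i\otimes\mathcal F_j^\vee)\big).
\]
By \cite[3.3.1]{Del}, the term $(i,j,b)$ is at most a constant times $q^{(\nu_i+\nu_j+b)/2}$. The sum is therefore $q^{\nu+\delta}(s_e+o(1))$, where $s_e$ comes from the terms with $\nu_i=\nu_j=\nu$ and $b=2\delta$.

By Poincar\'e duality, the eigenvalues of Frobenius in these terms have modulus $p^\delta$, and $p^\delta$ itself occurs exactly when there is a nonzero homomorphism between $\mathcal F_i$ and $\mathcal F_j$ on $X$, that is, when $i=j$. So $s_e$ is a finite linear combination of sequences $\zeta^e$ with $|\zeta|=1$, in which $\zeta=1$ has a positive coefficient. It is bounded and has positive mean, so the upper limit equals $p^{\nu+\delta}$.
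\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
Put $\mu_j(q):=\tr\big((\sM_q\sM_q^T)^j\big)$. Clearly $\mu_1(q)=O(q^2)$. By property $(c)$ and the Lang--Weil estimate \cite{LW},
\[
\mu_2(q)=\sum_{I\subset\{1,2\}^2}(-1)^{|I|}|S_I(\F_q)|=O(q^{7/2}).
\]
So $\|\sM_q\|^2=O(q^{7/4})$, and $\mu_{j+1}(q)=O(q^{7/4}\mu_j(q))$.

Now $\mu_j(q)$ is the sum of the squares of the entries of the product $\sM_q\sM_q^T\sM_q\cdots$ with $j$ factors. Expanding this product shows that its entries have the form considered in Lemma \ref{lem:weights}. Thus $\limsup_e\mu_j(p^e)^{1/e}=p^{a_j}$ with $a_j\in\Z\cup\{-\infty\}$. We have $a_1\le2$ and $a_{j+1}\le a_j+7/4$. By integrality $a_{j+1}\le a_j+1$, and so $a_j\le j+1$.

It remains to return to $e=1$. Expanding the trace writes $\mu_j(q)$ as a signed sum of the point counts of $4^j$ affine varieties. After adding variables for the inverses of $\Delta$, each is defined by $O(j)$ equations of degree $O(1)$ in $O(j)$ variables. Katz \cite{Katz} bounds the sum of the compactly supported Betti numbers of a variety defined by $r$ equations of degree at most $\delta$ in $N$ variables by $6\cdot2^r(r\delta+3)^{N+1}$. Hence
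\[
\mu_j(p^e)=\sum_\alpha n_\alpha\alpha^e\quad\text{for all }e\ge1,\qquad\text{with}\quad\sum_\alpha|n_\alpha|\le(2j)^{O(j)},
\]
where the $\alpha$ are distinct complex numbers and $n_\alpha\neq0$. The exponential growth rate of such a sum is $\max|\alpha|$, so every $\alpha$ satisfies $|\alpha|\le p^{j+1}$. It follows that
\[
\|\sM_p\|^{2j}\le\mu_j(p)\le(2j)^{O(j)}p^{j+1}.
\]
Take $j=\lceil\log p\rceil$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}
Put $Q:=L^{c_0}n^{1/2}$, with $c_0$ a large constant, and note that $\log Q\lesssim1$. Fix a finite Galois extension of $\Q$ that contains $\K_0$ and the coordinates of all the points. For each prime $p\le Q$ choose a uniformly random embedding $\iota_p$ of this field in $\Qb_p$.

Say that a point of $\tilde A$ or $\tilde B$ is \emph{$p$-rational} if $\iota_p$ maps its coordinates, and the image of $R$, into $\Z_p$. In that case reduction gives a homomorphism $R\to\F_p$, which depends only on $\iota_p$, and an $\F_p$-point of $U$ or $V$. Define
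\[
f_p(u,v):=\begin{cases}\sM_p(\bar u,\bar v)&\text{if $u,v$ are $p$-rational, with reductions $\bar u,\bar v$,}\\ 0&\text{otherwise.}\end{cases}
\]
Then $|f_p|\le m$. We estimate in two ways the sum
\[
\Sigma:=\sum_{(u,v)\in\tilde A\times\tilde B}\Big(\sum_{p\le Q}f_p(u,v)\Big)^2.
\]

\paragraph{Upper bound.}
Fix the embeddings and expand the square. The terms $f_p^2$ contribute $O(Qn^2)$. For $p\ne p'$, let $\mathbf a_{p,p'}$ be the vector that records, for each pair of residues, how many $u\in\tilde A$ are both $p$-rational and $p'$-rational with these reductions. Define $\mathbf b_{p,p'}$ in the same way from $\tilde B$. The sum of $f_pf_{p'}$ is zero unless both matrices are defined, and then Proposition \ref{prop:norm} gives
\[
\Big|\sum_{u,v}f_p(u,v)f_{p'}(u,v)\Big|=\big|\mathbf a_{p,p'}^T(\sM_p\otimes\sM_{p'})\mathbf b_{p,p'}\big|\lesssim Q\big(\|\mathbf a_{p,p'}\|^2+\|\mathbf b_{p,p'}\|^2\big).
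\]
The quantity $\|\mathbf a_{p,p'}\|^2$ counts the pairs $u,u'\in\tilde A$ that have the same reductions at both primes. If $u\ne u'$, then some coordinate of $u-u'$ is a nonzero short number. By Lemma \ref{lem:short}(c), the two points have the same reduction for $\lesssim1$ primes. Hence
\[
\sum_{p\neq p'}\|\mathbf a_{p,p'}\|^2\lesssim Q^2n+n^2,
\]
and likewise for $\mathbf b$. So for every choice of the embeddings,
\begin{equation}\label{eq:upper}
\Sigma\lesssim Qn^2+Q^3n.
\end{equation}

\paragraph{Lower bound.}
Let $(u,v)$ be one of the $N$ pairs to be counted, and put $\K:=\K_0(u,v)$. The polynomial $G(u,v,\cdot)$ is separable of degree $m\ge2$ and has a root in $\K$. So
\[
\K[w]/(G(u,v,w))=\K\times\K_2\times\dots\times\K_l
\]
is a product of $l\ge2$ number fields. By Lemma \ref{lem:short}, their degrees and the logarithms of their discriminants are $\lesssim1$.

Call $p$ \emph{good} if, at every prime of $\K$ above $p$, the image of $R$ and the coordinates of $u,v$ are integral and $\Delta(u,v)$ is a unit. The number of other primes is $\lesssim1$. Let $p$ be good. If $\iota_p(\K)\not\subset\Q_p$, then $f_p(u,v)=0$. If $\iota_p(\K)\subset\Q_p$, then by Hensel's lemma $f_p(u,v)+1$ is the number of roots of $\iota_pG(u,v,\cdot)$ in $\Q_p$. This is the number of extensions of $\iota_p|_\K$ to a homomorphism from $\K\times\K_2\times\dots\times\K_l$ to $\Q_p$. Write $a_{\K'}(p)$ for the number of embeddings of a field $\K'$ in $\Q_p$. Since $\iota_p|_\K$ is uniform among the $[\K:\Q]$ embeddings of $\K$,
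\[
\E f_p(u,v)=\frac{a_{\K_2}(p)+\dots+a_{\K_l}(p)}{[\K:\Q]}.
\]
Apply Lemma \ref{lem:primes} to $\K_2$. If $c_0$ is large enough, we get
\[
\E\sum_{p\le Q}f_p(u,v)\ge\frac{Q}{8[\K:\Q]\log Q}.
\]
By Jensen's inequality, $NQ^2\lesssim\E\Sigma$. Together with \eqref{eq:upper}, this gives
\[
N\lesssim n^2/Q+Qn\lesssim n^{3/2},
\]
which proves Theorem \ref{thm:sieve}. \qed

\section{Sets with small doubling}\label{sec:doubling}
We use two results from additive combinatorics. Let $X$ be a finite set with $|X+X|\le K|X|$. If $X$ lies in a torsion-free abelian group, then it is contained in a generalized arithmetic progression of rank $K^{O(1)}$ and size at most $\exp(K^{O(1)})|X|$ (Green and Ruzsa \cite{GR}). If $X\subset\Q^\rho$, then it has a subset of size at least $K^{-O(1)}|X|$ and affine dimension $O(\log K)$ (Gowers, Green, Manners, and Tao \cite{GGMT}). The first result will control the height, and the second the number of generators.

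\begin{lemma}\label{lem:cover}
Let $C\subset\C$ satisfy $|C|\le n$ and $|C+C|\le K|C|$, with $K\ge2$. Then $C$ is a union of $K^{O(1)}$ sets, each satisfying the hypothesis of Theorem \ref{thm:general} with $D=1$, $r=O(\log K)$, and $H=(K\log n)^{O(1)}$.
\end{lemma}
\begin{proof}
By \cite{GR} there are $\rho\le K^{O(1)}$, a $\Q$-linear map $\omega:\Q^\rho\to\C$, and integer vectors $v(z)$ with entries at most $\exp(K^{O(1)})n$ in absolute value, such that $\omega(v(z))=z$ for all $z\in C$. Let $W$ be the span of the vectors
\[
v(z_1)+v(z_2)-v(z_3)-v(z_4),\qquad z_i\in C,\quad z_1+z_2=z_3+z_4.
\]
Let $\bar v(z)$ be the orthogonal projection of $v(z)$ to $W^\perp$. By Cramer's rule its entries are rationals of height $(K\log n)^{O(1)}$. As $\omega$ vanishes on $W$, we still have $\omega(\bar v(z))=z$. The map $\bar v$ preserves the relations $z_1+z_2=z_3+z_4$, so $X:=\bar v(C)$ satisfies $|X+X|\le K|X|$.

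Let $X_0\subset X$ be the subset given by \cite{GGMT}. The number of translates of its affine span that meet $X$ is at most $|X+X_0|/|X_0|\le K^{O(1)}$. The part of $X$ in one translate spans a linear space of dimension $O(\log K)$. Choose a basis from this part, and let the $\omega_i$ be the images of the basis under $\omega$. By Cramer's rule again, the elements of the part have coordinates of height $(K\log n)^{O(1)}$ in this basis.
\end{proof}

Since $2^r=K^{O(1)}$, applying Theorem \ref{thm:general} to each of these sets proves Theorem \ref{thm:doubling}.

\section{Applications: Concentric circles and collinear triples}\label{sec:apps}
For $K\ge2$, call a finite set $C\subset\C$ \emph{$K$-structured} if $|C+C|\le K|C|$ or if its elements are $K$-short.

\begin{corollary}
Take three families of $n\ge3$ concentric circles in $\R^2$, with non-collinear centers. If the radii of one family, or their squares, form a $K$-structured set, then at most $n^{3/2}(K\log n)^{O(1)}$ points lie on a circle of each family.
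\end{corollary}
\begin{proof}
The squared distances from a point to the three centers determine the point and satisfy a quadratic equation $F=0$, which is non-special (see \cite{ES} and \cite[Section 1]{RSZ}). Being special is unaffected by local changes of a single variable, so the irreducible factors of $F(x,y,z^2)$ are non-special too. Apply Theorem \ref{thm:doubling} or \ref{thm:height}.
\end{proof}

\begin{corollary}
Take $n\ge3$ points on an irreducible curve of degree $d\ge4$ in $\C^2$. If their $x$-coordinates form a $K$-structured set, then they determine at most $n^{3/2}(K\log n)^{O_d(1)}$ collinear triples of distinct points.
\end{corollary}
\begin{proof}
The collinear triples of distinct points of the curve form a constructible set of bounded degree and dimension at most $2$. The map to the three $x$-coordinates is at most $d^3$-to-one. Components of dimension at most $1$ contribute $O(n)$ triples. Any two points of a triple leave at most $d$ choices for the third, so each two-dimensional component has dense image in some $Z(F)$, with $F$ irreducible of bounded degree and involving all three variables. If $F$ were special, collinearity would be group-related near a general triple of the component, and the proof of \cite[Theorem 6.1]{RSZ} would show that the curve is a line or a cubic. So Theorem \ref{thm:doubling} or \ref{thm:height} applies to $F$.
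\end{proof}

\appendix
\section{Tools from number theory}

\subsection{Heights}

\begin{lemma}\label{lem:short}
Let $L\ge2$.\\
$(a)$ If a formula of bounded length with short parameters defines a finite subset of $\C$, then the elements of this subset are short.\\
$(b)$ A field $\K$ generated by $O(1)$ short numbers has $[\K:\Q]+\log|\disc\K|\lesssim1$.\\
$(c)$ A nonzero short number is a unit at all primes except those above $\lesssim1$ rational primes.
\end{lemma}
\begin{proof}
For $(a)$, quantifier elimination shows that each element is a root of a nonzero polynomial of bounded degree, whose coefficients are integer polynomials in the parameters taken from a fixed finite list. The usual inequalities for heights of sums, products and roots then apply. For $(b)$, some combination of the generators with integer coefficients of size $\lesssim1$ is a short primitive element $\alpha$. If $\alpha$ has degree $D$, the discriminant of its minimal polynomial over $\Z$ is a nonzero multiple of $\disc\K$, of size at most $D^De^{2D^2h(\alpha)}$. For $(c)$, each rational prime in question contributes at least $\log2$ to $2\deg(\alpha)h(\alpha)$, where $\alpha$ is the given number.
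\end{proof}

The height of a polynomial is that of its vector of coefficients. We use the arithmetic B\'ezout inequality in the following form (see \cite[Sections 1.2 and 2.2]{KPS}). Irreducible varieties $W\subset\mathbb A^m$ over $\Qb$ have heights $h(W)\ge0$, with $h(\mathbb A^m)=O(m\log 2m)$. The height of a point is at least that of each of its coordinates. If $\deg f\le\delta$ and $W'$ is a component of $W\cap Z(f)$, then
\begin{equation}\label{eq:bezout}
h(W')\le\delta\,h(W)+\big(h(f)+\delta\log(m+1)\big)\deg W.
\end{equation}
The next lemma is of a familiar kind; compare Koiran \cite{Koi}.

\begin{lemma}\label{lem:point}
Consider $N$ polynomials in $m$ variables, of degree at most $\delta$, where $\delta\ge2$, and of height at most $H$. Suppose that each has its coefficients in some number field of degree at most $D$. For every $\tau\in\C^m$ there is $\tau'\in\Qb^m$ at which exactly the same polynomials vanish, with
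\[
[\Q(\tau'):\Q]\le(\delta D)^m\qquad\text{and}\qquad h(\tau_i')\le\delta^{O(m)}(H+\log2N).
\]
\end{lemma}
\begin{proof}
We construct irreducible varieties $\mathbb A^m=W_0\supset\dots\supset W_m=\{\tau'\}$, with $\dim W_j=m-j$ and $\deg W_j\le\delta^j$. As long as one of the given polynomials $f$ vanishes at $\tau$ but not on all of $W_j$, let $W_{j+1}$ be a component of $W_j\cap Z(f)$ through $\tau$. When this stops, the polynomials that vanish identically on $W_j$ are exactly those that vanish at $\tau$.

We maintain this property from then on. Let $t$ be a coordinate that is nonconstant on $W_j$. It omits at most $\deg W_j$ values, as one sees by restricting it to a general linear section of dimension one. The sets $W_j\cap Z(g)$, for the given $g$ with $g(\tau)\ne0$, have at most $N\delta\deg W_j$ components in all. So there is an integer $0\le a\le(N\delta+1)\delta^m$ such that $f:=t-a$ has a zero on $W_j$ and vanishes identically on none of these components. Let $W_{j+1}$ be any component of $W_j\cap Z(f)$.

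In both kinds of step, the conjugates of $W_{j+1}$ over a field of definition of $W_j$ and $f$ are components of $W_j\cap Z(f)$. By B\'ezout's theorem, the product of $\deg W_j$ and the degree of its field of definition therefore grows by a factor of at most $\delta D$. This gives the first bound, and iterating \eqref{eq:bezout} gives the second.
\end{proof}

\subsection{Primes}

\begin{theorem}[{\bf Zero-free half-plane}]\label{thm:qrh}
There is an absolute constant $\theta<1$ such that the Dedekind zeta function $\zeta_\K(s)$ of every number field $\K$ has no zero with $\mathrm{Re}\,s>\theta$.
\end{theorem}

This is contained in Liu \cite[Theorem 17.1]{Liu}, which extends the result of OpenAI \cite{OAI} for Dirichlet $L$-functions. It has also been announced by Cureton and Thorner; see Frei, Sofos, and Widmer \cite{FSW}, who derive an effective Chebotarev theorem from it. We need only the following standard consequence.

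\begin{lemma}\label{lem:primes}
Let $a_\K(p)$ be the number of embeddings of $\K$ in $\Q_p$, and put $\mathcal L:=2[\K:\Q]+\log|\disc\K|$. There is an absolute constant $c_1$ such that
\[
\sum_{p\le Q}a_\K(p)\ge\frac{Q}{4\log Q}\qquad\text{for all }Q\ge\mathcal L^{c_1}.
\]
\end{lemma}
\begin{proof}
We may assume $\theta\ge1/2$. Put $\sigma:=(1+\theta)/2$. Theorem \ref{thm:qrh} and the expansion of $\zeta_\K'/\zeta_\K$ over nearby zeros \cite[Proposition 5.7]{IK} give $(\zeta_\K'/\zeta_\K)(\sigma+it)=O(\mathcal L\log(|t|+2))$. Integrate $-\zeta_\K'/\zeta_\K$ against $Q^s/(s(s+1))$ and move the contour to $\mathrm{Re}\,s=\sigma$. This yields
\[
\sum_{N\mathfrak a\le Q}\Lambda(\mathfrak a)\Big(1-\frac{N\mathfrak a}{Q}\Big)=\frac Q2+O(\mathcal LQ^\sigma).
\]
Ramified primes, and ideals whose norm is not prime, contribute $O(\mathcal LQ^{1/2}\log Q)$. Every other term is at most $\log Q$ and corresponds to an embedding of $\K$ in some $\Q_p$ with $p\le Q$.
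\end{proof}

\end{document}
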